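\documentclass{article}

\usepackage{times}
\usepackage{xspace}
\usepackage{algorithmic}
\usepackage{algorithm}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{typearea}
\typearea{11}

\newcommand{\Ex}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\Prob}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Oh}[1]{\mathcal{O}\left(#1\right)}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\SP}{\textsc{Share Protocol}\xspace}
\newcommand{\etal}{{et al.}\xspace}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\floatname{algorithm}{Protocol}

\title{Concurrent Imitation Dynamics and the\\ Round Complexity of Combinatorial Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A market that is to allocate $m$ items almost efficiently needs interaction
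between its participants. We ask how much, in the model of Dobzinski, Nisan and
Oren: in each of $r$ rounds, subadditive bidders simultaneously broadcast
messages of polynomial length. The exponent of $m$ in the best approximation
ratio was known to lie between $1/4$ and $1/3$ for $r=1$, and between $1/(2r+3)$
and $1/(r+1)$ in general.

Our main result is that this exponent equals $1/(2r+2)$ for every $r$. We give a
protocol with ratio $\Oh{r\,m^{1/(2r+2)}}$ and prove a matching lower bound. The
protocol is a concurrent imitation process. Successful bids gain shares of an
item in proportion to the shares they already hold, and demands are capped at a
multiple of these shares so that simultaneous moves cannot overshoot by much.

For XOS bidders, the same process comes arbitrarily close to the best possible
ratio $\e/(\e-1)$ within $\Oh{\log m/\log\log m}$ rounds. This number of rounds
is optimal up to a constant factor.
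\end{abstract}

\section{Introduction}

We study markets in which all bidders speak at the same time and only a few
times. In a combinatorial auction, $m$ items are to be divided among $n$ bidders
so as to maximize the sum of their values. A valuation may have exponential size,
so a bidder can reveal only a small part of it. Which part matters depends on the
other bidders, and this is what interaction is for.

Dobzinski, Nisan and Oren~\cite{DNO} turned this observation into a quantitative
question. In every round, all bidders simultaneously write a message of
polynomial length on a blackboard. After $r$ rounds a planner reads the
blackboard and chooses an allocation. What is the best approximation ratio for
subadditive bidders? Their work and that of Assadi~\cite{Assadi} show that it is
$m^{\Theta(1/r)}$ for fixed $r$. To our knowledge, the exponent has not been
determined for any $r$, including $r=1$.

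The obstacle to fast protocols is \emph{overshooting}. If all bidders ask for
their favorite bundles at once, they may all ask for the same items, and then a
whole round serves a single bidder. Ackermann, Berenbrink, Fischer and
Hoefer~\cite{ABFH} deal with this effect in congestion games. They let players
imitate one another, so that the flow towards a strategy is proportional to its
present load, and they damp this flow until the resulting growth is harmless.
Each move can then be credited with its \emph{virtual gain}, the gain it would
have if nobody else moved, because the errors caused by concurrency consume only
a fraction of it. Since progress is multiplicative, logarithmically many rounds
suffice.

We carry the idea of bounded, proportional growth over to auctions. Think of each item as a unit population of
agents, every one of whom backs some bidder. The fraction backing bidder $i$ is
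its \emph{share} of the item. A bidder may demand an item only with a probability
of at most a fixed multiple of its share, which limits the overshoot whatever the
others do. Agents then imitate those who back a winning bid. In every round,
either the virtual gain is large, or the bidders of an optimal allocation
multiply their shares of the items they need. A share cannot exceed one, so the
second alternative cannot occur often.

\subsection{Our Results}

Our main result, in Section~\ref{sec:sub}, is that the optimal exponent for $r$
rounds is $1/(2r+2)$. For subadditive bidders, our \SP has ratio
\[ (4r+3)\,\bigl\lceil m^{1/(2r+2)}\bigr\rceil\enspace. \]
In particular, one round gives $\Oh{m^{1/4}}$ and two rounds give
$\Oh{m^{1/6}}$. The best previous bound in both cases was
$\tilde{\mathcal O}(m^{1/3})$. The reason for the improvement is that a protocol
with ratio about $k$ can spend the factor $k$ twice in every round. It can let
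demand exceed supply by a factor of $k$, and it can offer only a $1/k$ fraction
of each item. Shares then grow by a factor of $k^2$ per round.

We show that this cannot be improved. For fixed $r$, every protocol with
polynomial communication has ratio $\Omega((m/\log m)^{1/(2r+2)})$, even for XOS
bidders. We also consider the task of estimating the optimal welfare. Here our
protocol achieves the exponent $1/(2r+1)$, which matches the lower bound of
Assadi~\cite{Assadi}. So both exponents are now known, and they differ for
every~$r$.

In Section~\ref{sec:xos} we turn to constant ratios. For XOS bidders, a class
that includes submodular bidders, the protocol obtains a $1-1/\e-\epsilon$
fraction of the optimal welfare in $\Oh{\log m/\log\log m}$ rounds, for any fixed
$\epsilon>0$. Neither the fraction $1-1/\e$ nor the order of the number of rounds
can be improved. The protocol of~\cite{DNO} uses $\Oh{\log m}$ rounds and
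guarantees a polylogarithmic ratio.

As in~\cite{DNO,Assadi}, we count only rounds and bits. Bidders follow the
protocol, and their local computation is not restricted.

\subsection{Related Work}

Without a bound on the number of rounds, Feige~\cite{Feige} obtains ratio $2$ for
subadditive bidders by rounding the configuration LP. For XOS bidders, Dobzinski
and Schapira~\cite{DS} and Feige obtain $\e/(\e-1)$. Dobzinski, Nisan and
Schapira~\cite{DNS} show that a better constant for XOS bidders requires
exponential communication.

For one round, Dobzinski, Nisan and Oren~\cite{DNO} give a protocol with ratio
$\tilde{\mathcal O}(m^{1/3})$ and a lower bound with exponent $1/4$. For $r$
rounds they achieve $\tilde{\mathcal O}(r\,m^{1/(r+1)})$. We follow them in
treating small bundles by a matching. Alon, Nisan, Raz and
Weinstein~\cite{ANRW} prove the first multi-round lower bound in this model, for
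unit-demand bidders with short messages. Assadi~\cite{Assadi} extends their round
elimination technique to XOS bidders. He proves that, for fixed $r$ and
$\delta>0$, the optimal welfare cannot be estimated within a factor of
$m^{1/(2r+1)-\delta}$. One additional round turns an allocation into an estimate,
so this gives the exponent $1/(2r+3)$ for allocations. It also shows that
polylogarithmic ratios need $\Omega(\log m/\log\log m)$ rounds. Our lower bound
uses the recursion and the round elimination argument of~\cite{ANRW,Assadi}. The
difference is that we hide the owners of the items rather than a single bit, with
a bottom level modeled on the instance of~\cite{DNO}. Braverman, Mao and
Weinberg~\cite{BMW} observe, for two bidders and one round, that allocating can
be easier than estimating.

Several ingredients of our protocol have relatives elsewhere. Multiplicative
limits on concurrent moves appear in the work of Luby and Nisan~\cite{LN} and of
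Awerbuch and Khandekar~\cite{AK}. Ene, Nguyen and Vladu~\cite{ENV} evaluate such
moves at an upper bound on the next point. Wu and Zhang~\cite{WZ} study markets
in which shares respond proportionally to past success. D\"utting, Kesselheim and
Lucier~\cite{DKL} derive prices for subadditive bidders from lotteries with
bounded marginals. Saving a factor of $\log\log$ by growing in large steps is
known from distributed vertex cover~\cite{BCS}. Finally, Section~\ref{sec:xos}
uses the recurrence of the continuous greedy algorithm~\cite{CCPV} and the
rounding rule of~\cite{DS}.

\section{Combinatorial Auctions and Imitation Dynamics}

This section fixes the model, describes what a bidder reports, and states the
\SP.

\subsection{Auctions with Limited Interaction}

There is a set $M$ of $m$ items, and there are $n$ bidders. Bidder $i$ has a
monotone valuation $v_i\colon 2^M\to\mathbb R_{\ge0}$ with $v_i(\emptyset)=0$.
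For a vector $a\in\mathbb R^M$ we write $a(S)=\sum_{j\in S}a_j$. A valuation is
\emph{subadditive} if $v(S\cup S')\le v(S)+v(S')$ for all $S,S'$. It is
\emph{XOS} if $v(S)=\max_{a\in\mathcal A}a(S)$ for a finite set $\mathcal A$ of
non-negative vectors, called \emph{clauses}. XOS valuations are subadditive. We
assume that values and clause entries are integers with at most $b$ bits.

An \emph{allocation} consists of disjoint bundles $S_1,\ldots,S_n$, and its
\emph{welfare} is $\sum_i v_i(S_i)$. We denote an optimal allocation by
$O_1,\ldots,O_n$ and its welfare by $\OPT$.

In each round of a protocol, every bidder writes a message that depends on its
own valuation and on the messages of earlier rounds. The planner computes the
allocation from the messages alone. Protocols may be randomized. A protocol has
\emph{ratio} $\alpha$ if its expected welfare is at least $\OPT/\alpha$ on every
instance.

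A \emph{lottery} is a probability distribution over bundles, and a
\emph{profile} consists of one lottery per bidder. The \emph{load} of an item is
the expected number of bundles that contain it. The \emph{value} of a profile is
the sum of the bidders' expected values. By a theorem of Feige
(Fact~\ref{fact:feige} in the appendix), the planner can turn a profile with
loads at most $1$ into an allocation with half its value, without further
communication.

\subsection{Capped Demands and Their Prices}

Given a valuation $v$ and a vector of \emph{caps} $c\in\mathbb R^M_{\ge0}$,
consider the best lottery $y$ that respects the caps, together with the dual
program:
\begin{align*}
&\max\Bigl\{\sum_S y_S\,v(S)\;:\;\sum_S y_S=1,\quad
   \sum_{S\ni j}y_S\le c_j\ \ \forall j,\quad y\ge0\Bigr\}\enspace,\\
&\min\Bigl\{u+\langle\pi,c\rangle\;:\;u+\pi(S)\ge v(S)\ \ \forall S,\quad
   \pi\ge0\Bigr\}\enspace.
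\end{align*}
A \emph{capped demand} is a triple $(y,u,\pi)$ of basic optimal solutions. We
call $u$ the \emph{surplus} and $\pi_j$ the \emph{bid} for item $j$. The
constraint for $S=\emptyset$ shows that $u\ge0$. The lottery $y$ is supported on
at most $m+1$ bundles. Hence, the length of a capped demand is polynomial in $m$,
$b$ and the length of the caps.

For $0\le x\le c$, the \emph{$x$-thinning} of $y$ is the following lottery. Draw
$S$ from $y$, independently draw $\xi$ uniformly from $[0,1)$, and output
$S'=\{j\in S:\xi\,c_j<x_j\}$.

\begin{lemma}\label{lem:demand}
Let $(y,u,\pi)$ be a capped demand of a subadditive valuation $v$. Then $y$ has
value $u+\langle\pi,c\rangle$. Its $x$-thinning contains item $j$ with
probability at most $x_j$ and satisfies
\[ \Ex{v(S')}\;\ge\;\Ex{v(S)-v(S\setminus S')}\;\ge\;\langle\pi,x\rangle\enspace.\]
\end{lemma}

\begin{proof}
The first claim is strong duality. An item with $c_j>0$ lies in $S$ with
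probability at most $c_j$, and it is then kept with probability $x_j/c_j$. An
item with $c_j=0$ is never output. By complementary slackness,
$\Prob{j\in S}=c_j$ whenever $\pi_j>0$. Thus
$\Ex{\pi(S')}=\langle\pi,x\rangle$. Complementary slackness also gives
$v(S)=u+\pi(S)$ on the support of $y$. Subadditivity and dual feasibility now
yield
\[ v(S')\ge v(S)-v(S\setminus S')\ge u+\pi(S)-u-\pi(S\setminus S')=\pi(S')
   \enspace.\qedhere\]
\end{proof}

\subsection{The Share Protocol}

The \SP (Protocol~\ref{alg:share}) maintains a share $z_{ij}$ for every bidder
$i$ and item $j$. It has four parameters: an integer $N\ge1$, an
\emph{overshoot factor} $C\ge1$, a \emph{supply} $\sigma\in(0,1]$, and a
\emph{migration rate} $\beta\in(0,1]$. Initially, all shares equal $1/N$. We
allow $N<n$, since we only have to compete with $N$ bidders of the optimal
allocation.

\begin{algorithm}[htbp]
\caption{\SP, one round.}
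\label{alg:share}
\begin{algorithmic}
\STATE Every bidder $i$ sets $c_{ij}=C\,z_{ij}$ for all $j$ and writes a capped
demand $(y_i,u_i,\pi_i)$.
\FOR{every item $j$}
\STATE Let the \emph{price} $p_j$ be the largest $p\in\{\pi_{1j},\ldots,\pi_{nj}\}$
with $\sum_{i:\pi_{ij}\ge p}c_{ij}\ge\sigma$, or $0$ if there is none.
\STATE Bidder $i$ \emph{wins} item $j$ if $\pi_{ij}>p_j$. Update
\[ z_{ij}\;\leftarrow\;(1-\beta)\,z_{ij}+
   \begin{cases}\beta\,c_{ij}/\sigma&\text{if $i$ wins $j$,}\\
                0&\text{otherwise.}\end{cases}\]
\ENDFOR
\end{algorithmic}
\end{algorithm}

Prices and shares are functions of the blackboard, so every bidder can compute
them. Winning an item does not mean receiving it. It only increases the bidder's
share, and the allocation is chosen after the last round.

To see the purpose of the caps, suppose that a few items are attractive to
everybody. Without caps, all lotteries would concentrate on these items and say
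nothing about the others. With caps, a bidder soon exhausts its allowance for
the popular items and has to reveal its alternatives. If an item of $O_i$ is
wanted by few others, then either bidder $i$ can do well without more of it, or
its bid wins and its allowance grows.

\section{Imitation Dynamics with Subadditive Bidders}\label{sec:sub}

We first analyze a single round for arbitrary parameters. We then derive the
upper bound for $r$ rounds and show that it is tight.

\subsection{Progress in a Single Round}

The first lemma bounds the overshoot.

\begin{lemma}\label{lem:overshoot}
In every round, the caps of the winners of an item sum to less than $\sigma$. At
all times, $\sum_{i\in W}z_{ij}\le1$ for every item $j$ and every set $W$ of at
most $N$ bidders.
\end{lemma}

\begin{proof}
If item $j$ has a winner, let $p>p_j$ be the lowest winning bid. The winners are
exactly the bidders with $\pi_{ij}\ge p$, and their caps sum to less than
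$\sigma$ by the definition of $p_j$. The second claim holds initially. If it
holds before an update, then afterwards the sum is at most $(1-\beta)+\beta$, by
the first claim.
\end{proof}

Fix a round. The \emph{leaders} are the $\min\{N,n\}$ bidders with the largest
surplus, with ties broken by index. Let
\[ U=\sum_{i\text{ leader}}u_i\qquad\text{and}\qquad P=\sum_{j\in M}p_j\enspace.\]
For every item with $p_j>0$, fix amounts $0\le x_{ij}\le c_{ij}$ that sum to
$\sigma$ and vanish unless $\pi_{ij}\ge p_j$. Such amounts exist by the
definition of $p_j$. If $p_j=0$, let $x_{ij}=0$ for all $i$. Then
\begin{equation}\label{eq:revenue}
\sum_i\langle\pi_i,x_i\rangle\;\ge\;\sigma P\enspace.
\end{equation}
The planner knows $U$ and $P$, and it can realize both up to a known factor.

\begin{lemma}\label{lem:realize}
The lotteries of the leaders have total value at least $U$ and put load at most
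$C$ on every item. The $x_i$-thinnings of the lotteries of all bidders have total
value at least $\sigma P$ and put load at most $\sigma$ on every item.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:demand}, the lottery $y_i$ has value at least $u_i$. By
Lemma~\ref{lem:overshoot}, the caps of the leaders on any item sum to at most
$C$. The second statement follows from Lemma~\ref{lem:demand},
Inequality~(\ref{eq:revenue}) and $\sum_i x_{ij}\le\sigma$.
\end{proof}

Conversely, $U+P$ pays for all items whose shares fail to grow.

\begin{lemma}\label{lem:losers}
Let $Q_1,\ldots,Q_n$ be disjoint bundles, at most $N$ of them non-empty. If no
bidder $i$ wins an item of $Q_i$ in this round, then
$\sum_i v_i(Q_i)\le U+P$.
\end{lemma}

\begin{proof}
Dual feasibility gives $v_i(Q_i)\le u_i+\pi_i(Q_i)\le u_i+p(Q_i)$. Sum this over
the non-empty bundles. The surpluses are non-negative, so any $N$ of them sum to
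at most $U$. The bundles are disjoint, so their prices sum to at most $P$.
\end{proof}

\subsection{The Approximation Ratio after $r$ Rounds}

For an integer $k\ge1$, we run $r$ rounds with
\[ C=k,\qquad\sigma=1/k,\qquad\beta=1\enspace.\]
A win now multiplies a share by $k^2$, and otherwise the share drops to zero for
good. Let $A_i$ be the set of items that bidder $i$ wins in all $r$ rounds. In
the first round, every bidder also writes its values for the $m$ single items.

The planner considers $2r+1$ profiles with loads at most $1$, and it knows a
lower bound on the value of each. The first is a maximum weight matching between
bidders and single items. The others come from Lemma~\ref{lem:realize}, two for
each round $t$. In one of them, every leader uses its lottery with probability
$1/k$ and all remaining probability is on the empty bundle. This has value at
least $U_t/k$. The other consists of the thinned lotteries and has value at least
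$P_t/k$. Let $V$ be the largest of these $2r+1$ lower bounds.

\begin{lemma}\label{lem:main}
If $N\ge\min\{n,m/k\}$, then $\OPT\le(2r+1)\,k\,V+\sum_i v_i(A_i)$.
\end{lemma}

\begin{proof}
Consider the bidders with $|O_i|\le k$. By subadditivity, each non-empty such
$O_i$ contains an item of value at least $v_i(O_i)/k$. These items are distinct
and form a matching. Hence, these bidders contribute at most $kV$ to $\OPT$.

Let $W$ be the set of the other bidders, so that $|W|\le\min\{n,m/k\}\le N$. For
$i\in W$, let $Q_{it}$ consist of the items of $O_i$ for which $t$ is the first
round in which $i$ does not win. Then
$O_i\subseteq Q_{i1}\cup\dots\cup Q_{ir}\cup A_i$. By subadditivity and
Lemma~\ref{lem:losers},
\[ \sum_{i\in W}v_i(O_i)\;\le\;\sum_{t=1}^r(U_t+P_t)+\sum_i v_i(A_i)
   \;\le\;2r\,k\,V+\sum_i v_i(A_i)\enspace.\qedhere\]
\end{proof}

The planner does not know the values $v_i(A_i)$. However, few bidders are left
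on each item, so it can allocate these bundles blindly.

\begin{theorem}\label{thm:upper}
For subadditive bidders and every $r\ge1$, there is an $r$-round protocol with
ratio
\[ (4r+3)\,\Bigl\lceil\min\bigl\{m^{1/(2r+2)},\,n^{1/(2r+1)}\bigr\}\Bigr\rceil\]
whose messages have length polynomial in $m$, $b$ and $r$.
\end{theorem}

\begin{proof}
Let $k$ be the rounded minimum in the statement and let $N=k^{2r+1}$. Then
$N\ge m/k$ or $N\ge n$, so Lemma~\ref{lem:main} applies. All non-zero caps are
powers of $k$ with exponents between $-2r$ and $-2$, which gives the bound on the
message length.

If $j\in A_i$, then the cap $c_{ij}$ in round $r$ is $k\cdot k^{2(r-1)}/N=1/k^2$.
By Lemma~\ref{lem:overshoot}, these caps sum to less than $1/k$. Hence, every
item belongs to fewer than $k$ of the sets $A_i$. Number the corresponding
bidders for each item. The \emph{blind allocation} draws one
$h\in\{1,\ldots,k\}$ uniformly at random and gives every item to its $h$-th
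bidder, if there is one. The $k$ bundles that bidder $i$ may receive partition
$A_i$. By subadditivity, its expected value is at least $v_i(A_i)/k$.

With probability $1/(4r+3)$, the planner outputs the blind allocation. Otherwise,
it applies Fact~\ref{fact:feige} to a profile whose lower bound is $V$. The
expected welfare is at least
\[ \frac{4r+2}{4r+3}\cdot\frac V2+\frac1{4r+3}\sum_i\frac{v_i(A_i)}k
   \;\ge\;\frac{\OPT}{(4r+3)\,k}\enspace,\]
where the inequality is Lemma~\ref{lem:main}.
\end{proof}

If the planner has to know the welfare that it achieves, we omit the blind step.

\begin{corollary}\label{cor:estimate}
For subadditive bidders, $r$ rounds with messages of polynomial length suffice to
estimate $\OPT$ within a factor of $(4r+2)\lceil m^{1/(2r+1)}\rceil$.
\end{corollary}

\begin{proof}
Let $k=\lceil m^{1/(2r+1)}\rceil$ and $N=k^{2r}\ge m/k$. An item $j\in A_i$ would
have cap $c_{ij}=1/k=\sigma$ in round $r$, which contradicts
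Lemma~\ref{lem:overshoot}. So all $A_i$ are empty, and Lemma~\ref{lem:main} gives
$\OPT\le(2r+1)kV$. Fact~\ref{fact:feige} gives $V/2\le\OPT$.
\end{proof}

By the lower bound of Assadi~\cite{Assadi}, the exponent in
Corollary~\ref{cor:estimate} is optimal for every fixed $r$.

\subsection{A Matching Lower Bound}

We now show that the exponent in Theorem~\ref{thm:upper} is optimal as well.

\begin{theorem}\label{thm:lower}
Let $r,\kappa\ge1$ and $m\ge2$. Every $r$-round protocol in which each message has
$\kappa$ bits has ratio at least
\[ \frac1{3r+8}\left\lfloor\left(\frac m{9\,r\log_2(m\kappa)}\right)^{1/(2r+2)}
   \right\rfloor\enspace.\]
This holds for XOS bidders with clauses in $\{0,1\}^M$, on instances with $m$
items and at most $m$ bidders.
\end{theorem}

Let $k$ be the integer part in the statement. We may assume $k\ge3r+8$, since
otherwise there is nothing to prove. Set
\[ n=k^{2r+1},\qquad L=n\,\kappa\,k^2,\qquad\lambda=\lceil r\log_2L\rceil,\qquad
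   s=k\lambda,\qquad q=k^2+k-1\enspace.\]
We define distributions $\D_0,\ldots,\D_r$. An instance of $\D_t$ has $k^{2t+1}$
bidders and a fixed item set $M_t$. The \emph{input} of a bidder determines a
list of $L^t$ bundles of size $s$. Its value for a set $S$ is the maximum of
$|S\cap B|$ over the bundles $B$ on its list. One entry of each list is
\emph{planted}, and the other entries are \emph{decoys}. The planted bundles are
disjoint, and they are recorded as part of the instance. We allow messages to
depend on the whole input, which only strengthens the result.

In $\D_0$ there are $ks$ items, which are partitioned uniformly at random into
$k$ planted bundles of size $s$. The input of a bidder is its bundle.

For $t\ge1$, let $M_t=M_{t-1}\times[q]$, and divide the bidders into $k^2$ groups
of size $k^{2t-1}$. An instance of $\D_t$ is generated in three steps.
\begin{enumerate}
\item Independently for each $j\in M_{t-1}$, split $[q]$ uniformly at random into
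$k-1$ \emph{common} labels and one \emph{private} label $\psi_g(j)$ for each group
$g$. The \emph{window} $J_g(j)$ consists of the common labels and $\psi_g(j)$.
\item Draw $\ell^*\in[L]$ uniformly. For each group $g$, define maps
$\phi_{g1},\ldots,\phi_{gL}\colon M_{t-1}\to[q]$ as follows. Let
$\phi_{g\ell^*}=\psi_g$. For $\ell\ne\ell^*$, draw every $\phi_{g\ell}(j)$
independently and uniformly from $J_g(j)$. Write $\phi_g$ for the tuple of these
maps.
\item For each group $g$, draw an independent instance $Z_g$ of $\D_{t-1}$, and
identify its bidders with those of $g$. For $i\in g$, let $X_{i\ell^*}$ be the
input of $i$ in $Z_g$. For $\ell\ne\ell^*$, draw $X_{i\ell}$ independently of
everything else from the distribution of $i$'s input under $\D_{t-1}$.
\end{enumerate}
The input of bidder $i\in g$ is $(\phi_g,X_{i1},\ldots,X_{iL})$. For every $\ell$
and every bundle $B$ on the list of $X_{i\ell}$, its list contains the
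\emph{image} $\{(j,\phi_{g\ell}(j)):j\in B\}$. Its planted bundle is the image of
its planted bundle in $Z_g$, taken with $\ell=\ell^*$. Different groups have
different private labels, so the planted bundles are again disjoint.

Given the windows of group $g$, the labels $\psi_g(j)$ are independent and uniform
in their windows. Thus, given the windows, all $L$ maps of the group are
independent and identically distributed, whatever the value of $\ell^*$. It
follows that
\begin{equation}\label{eq:hidden}
\phi_g\text{ is independent of }\ell^*\enspace.
\end{equation}

Let $K$ be the union of the planted bundles. The \emph{score} of an allocation is
the fraction of the items of $K$ that go to the bidder for whom they are planted.

\begin{lemma}\label{lem:score}
For $0\le t\le r$, every $t$-round protocol with $\kappa$-bit messages has
expected score at most $(t+1)/k$ on $\D_t$.
\end{lemma}

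\begin{proof}
By fixing the random choices, it suffices to consider deterministic protocols. We
use induction on $t$. For $t=0$ the allocation is fixed, and the owner of each
item is uniform among $k$ bidders.

Let $t\ge1$. The score is the average of the scores within the groups. Fix a
group $g$ whose expected score is largest, and write $Z=Z_g$. Let $\Gamma$
comprise the random choices of steps 1 and 2, and note that $Z$ is independent of
$\Gamma$. Let $\Pi_i$ be the first message of bidder $i$, and let
$\Pi=(\Pi_i)_{i\in g}$.

We first show that $\Pi$ says little about $Z$. Given $\Gamma$, the variables
$X_{i1},\ldots,X_{iL}$ are independent and identically distributed, with a law
that does not depend on $\Gamma$. For a fixed value $\phi$ of $\phi_g$, let
$f(\phi,\ell)$ be the mutual information between $X_{i\ell}$ and the message
that $i$ writes on input $(\phi,X_{i1},\ldots,X_{iL})$. By
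Fact~\ref{fact:info}, $\sum_\ell f(\phi,\ell)\le\kappa$. Together with
(\ref{eq:hidden}), this gives
\[ I(\Pi_i;X_{i\ell^*}\mid\Gamma)=\Ex{f(\phi_g,\ell^*)}\le\kappa/L\enspace.\]
Given $(\Gamma,Z)$, the messages $\Pi_i$ are independent, and the law of $\Pi_i$
depends on $Z$ only through $X_{i\ell^*}$. Therefore,
\[ I(Z;\Gamma,\Pi)=H(\Pi\mid\Gamma)-\sum_{i\in g}H(\Pi_i\mid\Gamma,X_{i\ell^*})
   \le\sum_{i\in g}I(\Pi_i;X_{i\ell^*}\mid\Gamma)\le\frac{n\kappa}L=\frac1{k^2}
   \enspace.\]
By Fact~\ref{fact:info} again, the law of $(Z,\Gamma,\Pi)$ is within total
variation distance $1/k$ of the product of the laws of $Z$ and $(\Gamma,\Pi)$.

We now construct a protocol with $t-1$ rounds for an instance $Z$ of $\D_{t-1}$.
Public coins are used to draw $(\Gamma,\Pi)$ from its marginal law, and to draw
the inputs of all other groups from their law given $\Gamma$. Bidder $i$ uses its
real input as $X_{i\ell^*}$. It privately draws the remaining $X_{i\ell}$ from
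their law given $(\Gamma,X_{i\ell^*},\Pi_i)$, or arbitrarily if this condition has
probability zero. The bidders then execute rounds $2,\ldots,t$ of the given
protocol, with $\Pi$ as their first messages. Everybody can compute the messages
of the other groups. At the end, item $j$ goes to bidder $i\in g$ if
$(j,\psi_g(j))$ does.

Consider the true distribution $\D_t$, conditioned on $(Z,\Gamma,\Pi)$. The
remaining sub-inputs of different bidders of $g$ are independent of each other and
of the other groups, because each $\Pi_i$ is a function of the input of $i$
alone. Moreover, they have exactly the laws used in the simulation. Hence, the
simulation differs from a true execution only in the law of $(Z,\Gamma,\Pi)$, and
its expected score is at least that of group $g$ minus $1/k$. By induction, the
expected score of the simulation is at most $t/k$.
\end{proof}

It remains to show that decoys do not help.

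\begin{lemma}\label{lem:decoy}
Under $\D_r$, the maximum of $|B\cap K|$ over the decoys $B$ of any fixed bidder
has expectation at most $7s/k$.
\end{lemma}

\begin{proof}
Call a decoy \emph{heavy} if $|B\cap K|\ge6\lambda$. We show by induction that,
under $\D_t$, a bidder has at most $L^t\,2^{-6\lambda}$ heavy decoys in
expectation. For $t=0$ there are no decoys. Let $t\ge1$ and $i\in g$.

For $\ell=\ell^*$, an item $(j,\psi_g(j))$ lies in $K$ exactly if $j$ is planted
in $Z_g$. So these decoys are heavy exactly if they are heavy in $Z_g$, and they
contribute at most $L^{t-1}2^{-6\lambda}$.

For $\ell\ne\ell^*$, note that all items of $K$ carry private labels, and the only
private label in $J_g(j)$ is $\psi_g(j)$. Hence, $(j,\phi_{g\ell}(j))\in K$
requires $\phi_{g\ell}(j)=\psi_g(j)$. These events have probability $1/k$ and are
independent of each other and of $X_{i\ell}$. For each of the $(L-1)L^{t-1}$
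decoys of this kind, $|B\cap K|$ is therefore at most a binomial variable with
mean $s/k=\lambda$. By Fact~\ref{fact:chernoff}, the decoy is heavy with
probability at most $2^{-6\lambda}$. This completes the induction.

Thus, a heavy decoy exists with probability at most
$L^r2^{-6\lambda}\le L^{-5r}\le1/k$, and the expected maximum is at most
$6\lambda+s/k=7s/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Under $\D_r$ we have $\OPT=|K|=ns$. Since $r\le k$,
\[ \frac{|M_r|}{|K|}=\Bigl(\frac q{k^2}\Bigr)^r\le\Bigl(1+\frac1k\Bigr)^r
   \le1+\frac{2r}k\le3\enspace.\]
We have $n\le k^{2r+2}\le m$ and $L\le m^2\kappa$, and hence
$\lambda\le3r\log_2(m\kappa)$. It follows that
$|M_r|\le3k^{2r+2}\lambda\le m$. We add worthless items to obtain exactly $m$
items and ignore them below.

Let $O_i$ be the planted bundle of bidder $i$. Any allocation satisfies
\[ v_i(S_i)\;\le\;|S_i\cap O_i|+|S_i\setminus K|
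   +\max_{B\text{ decoy of }i}|B\cap K|\enspace.\]
Sum over the bidders and take expectations. By Lemma~\ref{lem:score}, the bound on
$|M_r|/|K|$, and Lemma~\ref{lem:decoy}, the expected welfare is at most
\[ \Bigl(\frac{r+1}k+\frac{2r}k+\frac7k\Bigr)\,ns=\frac{3r+8}k\,\OPT\enspace.\]
Some instance in the support of $\D_r$ does no better than this average.
\end{proof}

Theorems~\ref{thm:upper} and~\ref{thm:lower} together determine the exponent.

\begin{corollary}
For every fixed $r$, the best ratio of an $r$-round protocol with polynomial
communication is $\Oh{m^{1/(2r+2)}}$ and
$\Omega\bigl((m/\log m)^{1/(2r+2)}\bigr)$. This holds both for subadditive and
for XOS bidders.
\end{corollary}

The hard instance has $n=k^{2r+1}$ bidders. So, for fixed $r$, the bound
$\Oh{n^{1/(2r+1)}}$ of Theorem~\ref{thm:upper} is tight up to a constant factor
when there are sufficiently many items.

\section{Fast Convergence to Near-Optimal Allocations}\label{sec:xos}

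The ratio in Theorem~\ref{thm:upper} contains a factor of $r$, because the planner
uses the lotteries of only one round. For XOS bidders we can add up the gains of
all rounds. To this end, we view the auction as a congestion game and follow a
potential function.

Let $\mathcal A_i$ be the set of clauses of bidder $i$, and let $\epsilon\le1/2$
be the inverse of an integer. We run the \SP with
\[ N=\min\{n,m\},\qquad R=\max\bigl\{3,\lceil\sqrt{\ln N}\,\rceil\bigr\},\qquad
   C=R/\epsilon,\qquad\sigma=1,\qquad\beta=\epsilon\enspace,\]
for
\[ r=\left\lceil\max\left\{\frac{C+1}\epsilon,\;
   \frac{\ln N}{\epsilon\ln R}\right\}\right\rceil\]
rounds. For every item $j$ and every level $h\in\{1,\ldots,2^b\}$ there is a
\emph{resource} $(j,h)$. It has a congestion $Y_{jh}$, which is initially zero,
and it pays $\e^{-Y_{jh}}$. The potential is
\[ \Phi=\sum_{j,h}\bigl(1-\e^{-Y_{jh}}\bigr)\enspace.\]
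Let $\rho_{jh}$ be $\e^{-Y_{jh}}$ rounded down to a multiple of $\epsilon$. In
each round, bidder $i$ executes the protocol with its \emph{residual valuation}
\[ \tilde v_i(S)=\max_{a\in\mathcal A_i}\tilde a(S)\enspace,\qquad\text{where}\qquad
   \tilde a_j=\sum_{h=1}^{a_j}\rho_{jh}\enspace.\]
This valuation is XOS, so Lemmas~\ref{lem:demand}--\ref{lem:losers} apply to it.
With every bundle $S$ in the support of its lottery, the bidder also writes a
clause $a^S\in\mathcal A_i$ that attains $\tilde v_i(S)$.

The messages define a random \emph{claim} $\chi_i$ for every bidder. Draw $S$ from
$y_i$. If $i$ is a leader, let $S'=S$. Otherwise, let $S'$ be the $x_i$-thinning.
Set $\chi_{ij}=a^S_j$ for $j\in S'$ and $\chi_{ij}=0$ for all other items. At the
end of the round, the congestion $Y_{jh}$ increases by
\[ \Delta Y_{jh}=\frac1r\sum_i\Prob{\chi_{ij}\ge h}\enspace.\]
The \emph{virtual gain} of the round is $\sum_{j,h}\rho_{jh}\,\Delta Y_{jh}$. It
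evaluates every claim at the payoffs that held before the round. As
in~\cite{ABFH}, the key step is that the true gain is not much smaller.

\begin{lemma}\label{lem:gain}
In every round, the potential increases by at least $(1-\epsilon)(U+P)/r$.
\end{lemma}

\begin{proof}
The virtual gain equals $\frac1r\sum_i\Ex{\tilde a^S(S')}$. For a leader, the
expectation is $u_i+\langle\pi_i,c_i\rangle\ge u_i+\langle\pi_i,x_i\rangle$, by
Lemma~\ref{lem:demand}. For any other bidder,
\[ \tilde a^S(S')=\tilde v_i(S)-\tilde a^S(S\setminus S')
   \ge\tilde v_i(S)-\tilde v_i(S\setminus S')\enspace,\]
so the expectation is at least $\langle\pi_i,x_i\rangle$, by the same lemma. By
Inequality~(\ref{eq:revenue}), the virtual gain is at least $(U+P)/r$.

By Lemma~\ref{lem:realize}, the leaders put load at most $C$ on an item, and the
other bidders put load at most $1$ on it. Hence,
$\Delta Y_{jh}\le(C+1)/r\le\epsilon$. Since $1-\e^{-\delta}\ge(1-\delta)\,\delta$
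for $\delta\ge0$, the potential increases by
\[ \sum_{j,h}\e^{-Y_{jh}}\bigl(1-\e^{-\Delta Y_{jh}}\bigr)
   \;\ge\;(1-\epsilon)\sum_{j,h}\rho_{jh}\,\Delta Y_{jh}\enspace.\qedhere\]
\end{proof}

By Lemma~\ref{lem:losers}, the quantity $U+P$ accounts for all items of the
optimum except those that their owners win. Such wins are rare.

\begin{lemma}\label{lem:wins}
Every bidder wins every item in at most $3\epsilon r$ rounds.
\end{lemma}

\begin{proof}
A win multiplies the share by at least $\epsilon C=R$. Any other round multiplies
it by $1-\epsilon\ge\e^{-2\epsilon}$. The share starts at $1/N$ and never exceeds
$1$, by Lemma~\ref{lem:overshoot}. So the number $w$ of wins satisfies
$w\ln R\le\ln N+2\epsilon r$. Now use $\ln N\le\epsilon r\ln R$ and $\ln R\ge1$.
\end{proof}

\begin{theorem}\label{thm:xos}
For XOS bidders, there is a deterministic protocol that achieves welfare at least
$(1-1/\e-4\epsilon)\,\OPT$. For $N=\min\{n,m\}\ge3$, it uses
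\[ \Oh{\frac{\log N}{\epsilon\log\log N}+\frac{\sqrt{\log N}}{\epsilon^2}}\]
rounds, and its messages have length polynomial in $m$, $b$ and $1/\epsilon$.
\end{theorem}

\begin{proof}
The number of rounds follows from the choice of $r$. Residual values are multiples
of $\epsilon$ and at most $m2^b$. Every share is $1/N$ times a product of at most
$r$ factors from $\{1-\epsilon,\,1-\epsilon+R\}$. This bounds the length of the
messages.

For $j\in O_i$, let $o_j$ be the entry for $j$ in a fixed clause that attains
$v_i(O_i)$, and let $o_j=0$ for unallocated items. Then $\sum_j o_j=\OPT$. Let
$\Phi_t$ be the potential before round $t$. Let $D_t$ be the sum of $o_j$ over
the items $j$ that their owner in the optimal allocation wins in round $t$. By
Lemma~\ref{lem:wins},
\[ \sum_{t=1}^r D_t\le3\epsilon r\,\OPT\enspace.\]

Fix a round $t$, and let $Q_i$ be the set of items of $O_i$ that $i$ does not win.
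At most $N$ of these bundles are non-empty. Using Lemma~\ref{lem:losers}, then
$\rho_{jh}\le1$, and then $\rho_{jh}\ge1-\epsilon-(1-\e^{-Y_{jh}})$, we get
\[ U+P\;\ge\;\sum_i\tilde v_i(Q_i)\;\ge\;\sum_j\sum_{h=1}^{o_j}\rho_{jh}-D_t
   \;\ge\;(1-\epsilon)\,\OPT-\Phi_t-D_t\enspace.\]
Let $G_t=(1-\epsilon)\,\OPT-\Phi_t$ and $\gamma=(1-\epsilon)/r$. By
Lemma~\ref{lem:gain}, $G_{t+1}\le(1-\gamma)\,G_t+\gamma D_t$. Consequently,
\[ G_{r+1}\;\le\;\e^{-(1-\epsilon)}(1-\epsilon)\,\OPT+\gamma\sum_t D_t
   \;\le\;\Bigl(\frac1\e+3\epsilon\Bigr)\OPT\enspace,\]
and so $\Phi_{r+1}\ge(1-1/\e-4\epsilon)\,\OPT$.

It remains to find an allocation with welfare at least $\Phi_{r+1}$. Independently
for each bidder, choose a round uniformly at random and draw the bidder's claim
$\chi_i$ from that round. Then $\sum_i\Prob{\chi_{ij}\ge h}$ is the final
congestion $Y_{jh}$, and
\[ \Ex{\sum_j\max_i\chi_{ij}}
   =\sum_{j,h}\Bigl(1-\prod_i\bigl(1-\Prob{\chi_{ij}\ge h}\bigr)\Bigr)
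   \ge\Phi_{r+1}\enspace.\]
The planner knows all claims, so it can select an outcome that is at least as good
as this expectation. It gives each item to a bidder with the highest claim. Every
claim is dominated by a clause of its bidder, so the welfare is at least
$\sum_j\max_i\chi_{ij}$.
\end{proof}

\begin{corollary}
With polynomial communication, $\Theta(\log m/\log\log m)$ rounds are necessary
and sufficient for XOS bidders and any constant ratio larger than $\e/(\e-1)$. The
same holds for subadditive bidders and ratio $\log^{3/2}m$.
\end{corollary}

\begin{proof}
The first upper bound is Theorem~\ref{thm:xos}. For the second, apply
Theorem~\ref{thm:upper} with $r=\lceil\log m/\log\log m\rceil$. Then
$m^{1/(2r+2)}\le\sqrt{\log m}$, so the ratio is $o(\log^{3/2}m)$. Necessity is due
to Assadi~\cite{Assadi} and also follows from Theorem~\ref{thm:lower}. Indeed, if
$r\le\log m/(24\log\log m)$ and $m$ is large, then the integer part in that
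theorem is at least $\lfloor m^{1/(8r)}\rfloor\ge\lfloor\log^3m\rfloor$, and the
ratio is $\Omega(\log^2m)$.
\end{proof}

\section{Conclusion}

Concurrent imitation with bounded overshoot is an essentially optimal way to spend
a few rounds of interaction in a combinatorial auction. With $r$ rounds, the best
exponent is $1/(2r+2)$ for finding an allocation and $1/(2r+1)$ for estimating its
optimal welfare. For XOS bidders, the least number of rounds that permits any
constant ratio already suffices, up to a constant factor, to approach the best
one.

Some questions remain. For growing $r$, Theorems~\ref{thm:upper}
and~\ref{thm:lower} differ by a factor of order $r^2(\log m)^{1/(2r+2)}$. For
general subadditive bidders we do not obtain a constant ratio, because
Section~\ref{sec:xos} relies on clauses, and we do not know whether
polylogarithmically many rounds suffice for one. Finally, our hard instances are
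XOS but not submodular, so fewer rounds may be enough for submodular bidders.

\begin{thebibliography}{99}\small

\bibitem{ABFH} H.~Ackermann, P.~Berenbrink, S.~Fischer, and M.~Hoefer.
Concurrent imitation dynamics in congestion games. arXiv, 2008; \emph{Proc.\ PODC}, 2009.

\bibitem{ANRW} N.~Alon, N.~Nisan, R.~Raz, and O.~Weinstein.
Welfare maximization with limited interaction. In \emph{Proc.\ FOCS}, 2015.

\bibitem{Assadi} S.~Assadi.
Combinatorial auctions do need modest interaction. In \emph{Proc.\ EC}, 2017.

\bibitem{AK} B.~Awerbuch and R.~Khandekar.
Greedy distributed optimization of multi-commodity flows. In \emph{Proc.\ PODC}, 2007.

\bibitem{BCS} R.~Bar-Yehuda, K.~Censor-Hillel, and G.~Schwartzman.
A distributed $(2+\epsilon)$-approximation for vertex cover in
$O(\log\Delta/\epsilon\log\log\Delta)$ rounds. \emph{J.\ ACM}, 64(3), 2017.

\bibitem{BMW} M.~Braverman, J.~Mao, and S.~M. Weinberg.
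On simultaneous two-player combinatorial auctions. In \emph{Proc.\ SODA}, 2018.

\bibitem{CCPV} G.~Calinescu, C.~Chekuri, M.~P\'al, and J.~Vondr\'ak.
Maximizing a monotone submodular function subject to a matroid constraint.
\emph{SIAM J.\ Comput.}, 40(6), 2011.

\bibitem{CT} T.~M. Cover and J.~A. Thomas.
\emph{Elements of Information Theory}. Wiley, second edition, 2006.

\bibitem{DNO} S.~Dobzinski, N.~Nisan, and S.~Oren.
Economic efficiency requires interaction. In \emph{Proc.\ STOC}, 2014.

\bibitem{DNS} S.~Dobzinski, N.~Nisan, and M.~Schapira.
Approximation algorithms for combinatorial auctions with complement-free bidders.
\emph{Math.\ Oper.\ Res.}, 35(1), 2010.

\bibitem{DS} S.~Dobzinski and M.~Schapira.
An improved approximation algorithm for combinatorial auctions with submodular
bidders. In \emph{Proc.\ SODA}, 2006.

\bibitem{DKL} P.~D\"utting, T.~Kesselheim, and B.~Lucier.
An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions.
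In \emph{Proc.\ FOCS}, 2020.

\bibitem{ENV} A.~Ene, H.~L. Nguyen, and A.~Vladu.
Submodular maximization with matroid and packing constraints in parallel.
In \emph{Proc.\ STOC}, 2019.

\bibitem{Feige} U.~Feige.
On maximizing welfare when utility functions are subadditive.
\emph{SIAM J.\ Comput.}, 39(1), 2009.

\bibitem{LN} M.~Luby and N.~Nisan.
A parallel approximation algorithm for positive linear programming.
In \emph{Proc.\ STOC}, 1993.

\bibitem{MU} M.~Mitzenmacher and E.~Upfal.
\emph{Probability and Computing}. Cambridge University Press, 2005.

\bibitem{WZ} F.~Wu and L.~Zhang.
Proportional response dynamics leads to market equilibrium.
In \emph{Proc.\ STOC}, 2007.

\end{thebibliography}

\begin{appendix}
\section{Appendix}

\subsection{Useful Facts}

Besides linear programming duality and basic properties of entropy, our proofs use
the following published results.

\begin{fact}[Oblivious rounding, Feige~\cite{Feige}]\label{fact:feige}
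There is a randomized procedure that receives a profile of lotteries with load at
most $1$ on every item, has no access to the valuations, and outputs an
allocation. If all valuations are monotone and subadditive, then the expected
welfare of this allocation is at least half the value of the profile.
\end{fact}

\begin{fact}[Chernoff, see~\cite{MU}]\label{fact:chernoff}
If $X$ is a sum of independent Bernoulli variables and $\tau\ge6\,\Ex{X}$, then
$\Prob{X\ge\tau}\le2^{-\tau}$.
\end{fact}

\begin{fact}[see~\cite{CT}]\label{fact:info}
Let all random variables be finite, and measure information in bits. If
$X_1,\ldots,X_L$ are independent, then $\sum_\ell I(\Pi;X_\ell)\le H(\Pi)$ for
every $\Pi$. Moreover, by Pinsker's inequality, the total variation distance
between the law of a pair $(Z,Z')$ and the product of its marginals is at most
$\sqrt{I(Z;Z')}$.
\end{fact}

\end{appendix}

\end{document}
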